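\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Mas}{\mathrm{Mas}}
\newcommand{\mean}{\mathrm{mean}}
\newcommand{\tHam}{\widetilde{\mathrm{Ham}}}

\begin{document}

\title[The defect of the Entov--Polterovich quasimorphism]{Slopes of Floer filtrations and the defect of the Entov--Polterovich quasimorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

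\begin{abstract}
Given a monotone Lagrangian torus and a nondegenerate critical point of its potential, we filter the Floer complex by action and assign a slope to each Hamiltonian isotopy. The slope gives a universal upper bound for the defect of the associated Entov--Polterovich quasimorphism. We show that the bound is attained on a large class of toric Fano manifolds. In particular the Calabi quasimorphism of $\C\bP^n$, with lines of area one, has defect exactly $n/(2n+2)$. We also find the optimal constant in the Poisson bracket inequality for the quasi-state of the two-sphere.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n$. A theorem of Entov and Polterovich \cite{EP1,EP2} attaches a homogeneous quasimorphism
$$\mu_e:\tHam(M)\to\R,\qquad \mu_e(\phi)=\lim_{N\to\infty}\frac{c(e;\phi^N)}{N},$$
to each idempotent $e$ of quantum homology which is the unit of a field factor. Here $c$ is the spectral invariant of a mean-normalized Hamiltonian.\footnote{The normalization of \cite{EP1} differs from ours by the factor $-\int_M\omega^n$. We use complex coefficients throughout.} Its \emph{defect}
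$$D(\mu_e)=\sup_{\phi,\psi}\,|\mu_e(\phi\psi)-\mu_e(\phi)-\mu_e(\psi)|$$
is the constant on which quantitative applications depend, such as the lower bounds for commutator length and for Poisson brackets.

The value of this constant has remained unknown. For the sphere of area one, Entov, Polterovich and Zapolsky proved $D\le2$ \cite[Proposition 1.6]{EPZ}. Kislev and Shelukhin \cite{KS} deduced $D\le 2n/(n+1)$ for $\C\bP^n$ from their bound on the spectral norm. They also bounded the spectral norms of several Lagrangians, including $\R\bP^n$ in characteristic two. To our knowledge the defect has not been computed for any closed manifold.

In \cite{CHL}, Cho, Hong and Lau fixed a reference Lagrangian torus $L$ and let the flat connection on it vary. The Floer complex of $L$ with any other Lagrangian then becomes a matrix factorization of the potential $W$ of $L$, and $L$ itself goes to a factorization whose leading term is a Koszul differential. Their aim was homological mirror symmetry. The Floer homology we use to compute defects is the cohomology of their factorization at a critical point of $W$.

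The argument goes as follows. All Hamiltonian images of $L$ give homotopic Floer complexes, but the action filtrations on these differ. At a nondegenerate critical point of $W$ the Floer homology is a Clifford algebra. Each Hamiltonian isotopy therefore defines a filtration on one fixed Clifford algebra. Instead of the level of the unit, which is the usual spectral invariant, we take the average of all $2^n$ levels. After subtracting a constant we call it the \emph{slope}. Duality makes the slope exactly antisymmetric, and the Clifford multiplication makes it almost additive, with an explicit error.

\begin{theorem}\label{thm:upper}
Let $M$ be closed and simply connected, with $[\omega]=A\,c_1(M)$ and $A>0$. Let $L\subset M$ be a monotone Lagrangian torus, and let $\rho$ be a nondegenerate critical point of its potential. Then $(L,\rho)$ defines a homogeneous quasimorphism $\mu_\rho$ on $\tHam(M)$ with
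$$D(\mu_\rho)\le \frac{nA}{2}.$$
If $\mu_e$ is an Entov--Polterovich quasimorphism and $e$ acts nontrivially on the Floer homology of $(L,\rho)$, then $\mu_e=\mu_\rho$.
\end{theorem}

In Section \ref{sec:balanced} we prove that equality holds as soon as $L$ has a Hamiltonian image whose mirror factorization has all its generators at one level. In Section \ref{sec:toric} we construct such images in toric manifolds. This gives our main result.

\begin{theorem}\label{thm:main}
Let $M$ be a monotone toric manifold with moment polytope $A\cdot P$, where $P\subset\R^n$ is reflexive. Assume that
\begin{equation}\label{eq:star}
\text{there are linearly independent } v_1,\dots,v_n\in\Z^n \text{ with } \pm\tfrac12v_j\in \mathrm{int}\,P.
\end{equation}
Then every Entov--Polterovich quasimorphism of $M$ has defect exactly $nA/2$. In particular, if lines in $\C\bP^n$ have area one, its Calabi quasimorphism satisfies
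$$D(\mu)=\frac{n}{2(n+1)}.$$
\end{theorem}

Condition \eqref{eq:star} holds for projective spaces and is preserved by products. It follows in general from Ewald's conjecture that $P\cap(-P)$ contains a lattice basis. \O bro verified that conjecture for $n\le7$ \cite{Ob} (see \cite{Mc}), so the theorem covers all monotone toric manifolds of real dimension at most $14$. We do not know whether \eqref{eq:star} can be dropped in higher dimensions.

As an application we obtain the following inequality for the quasi-state $\zeta$ associated with $\mu_\rho$.

\begin{theorem}\label{thm:pb}
In the situation of Theorem \ref{thm:upper}, all $F,G\in C^\infty(M)$ satisfy
$$|\zeta(F+G)-\zeta(F)-\zeta(G)|^2\le \frac{nA}{2}\,\|\{F,G\}\|_{C^0}.$$
The constant is optimal for the product of equators in $(S^2)^n$. In particular, the best constant for the sphere of area one is $1/4$.
\end{theorem}

We also obtain a sharp inequality of Milnor--Wood type (Corollary \ref{cor:MW}).

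Several ingredients have earlier sources. The Clifford structure was found by Cho \cite{Ch}. Kislev and Shelukhin \cite{KS} averaged spectral invariants over the powers of a generator of quantum homology, and for $n=1$ our upper bound is a short step from their estimate for the equator. Lemma \ref{lem:ss} is an instance of the Kempf--Ness criterion for semistability \cite{KN}. The lower bound uses Struwe's monotonicity trick \cite{St}. The isotopies in Section \ref{sec:toric} are of the kind used in the theory of probes \cite{Mc,Br}.

\section{Floer potential and filtered Floer complex}\label{sec:floer}

We work in the following setting, where classical transversality is sufficient.

\begin{assumption}\label{assum}
The manifold $M$ is closed and simply connected, and $[\omega]=A\,c_1(M)$ with $A>0$. The Lagrangian torus $L$ is oriented and spin, and $\omega=\frac A2\Mas$ on $\pi_2(M,L)$, where $\Mas$ is the Maslov index. The point $\rho\in H^1(L;\C^\times)$ is a nondegenerate critical point of the Floer potential
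$$W(z)=\sum_{\Mas(\beta)=2}n_\beta\,z^{\partial\beta},$$
where $n_\beta$ counts holomorphic discs of class $\beta$ through a generic point of $L$.
\end{assumption}

\subsection{Spectral invariants}
It is convenient not to normalize Hamiltonians. Let $\cG=\tHam(M)\times\R$. A Hamiltonian $H$ defines an element $\phi_H\in\cG$, whose second component is the time integral of the mean value of $H_t$. Concatenation of Hamiltonians corresponds to the product in $\cG$, and $\overline H_t=-H_{1-t}$ generates $\phi_H^{-1}$.

We call $H$ nondegenerate if $\phi_H(L)$ is transverse to $L$. In that case the Floer complex $CF_*(H)$ of $(L,\rho)$ is generated by the Hamiltonian chords $x$ from $L$ to $L$, together with cappings $\hat x$. Cappings of equal area are identified. A generator has a degree $|\hat x|$ and an action
$$\cA(\hat x)=\int H_t(x(t))\,dt-\omega(\hat x).$$
Since $W$ is not constant, there is a disc of Maslov index two. Recapping by it is an invertible operator $\tau$ which lowers degree by $2$ and action by $A$. Hence the \emph{level}
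$$\fa(x)=\cA(\hat x)+\tfrac A2\,(n-|\hat x|)$$
depends only on the chord.

The homology $HF_*$ is an algebra independent of $H$, with unit $1\in HF_n$. For a nonzero homogeneous class $a$, let $\ell(a;H)$ be the least action at which $a$ is represented. We use the following results of Leclercq and Zapolsky \cite{LZ}; see \cite{Za} for the underlying Floer theory. The holonomy weights of $\rho$ do not affect any of the action estimates.

\begin{enumerate}
\item[(S1)] If $H$ is nondegenerate, then $\ell(a;H)$ is the action of a capped chord of the same degree as $a$. Moreover $\ell(\tau a;H)=\ell(a;H)-A$.
\item[(S2)] The invariant extends to all $H$, depends only on $\phi_H\in\cG$, and satisfies
$$\int\min(K_t-H_t)\,dt\le\ell(a;K)-\ell(a;H)\le\int\max(K_t-H_t)\,dt.$$
\item[(S3)] $\ell(ab;\phi\psi)\le\ell(a;\phi)+\ell(b;\psi)$.
\item[(S4)] If $H$ equals a constant $r$ on $L$, then $\ell(1;H)=r$.
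\item[(S5)] $\ell(e\bullet1;\phi)\le c(e;\phi)$, where $\bullet$ is the action of the quantum homology of $M$.
\item[(S6)] Reversal of chords identifies $CF_*(\overline H)$ with the dual complex of $CF_*(H)$. It replaces action $r$ by $-r$ and degree $j$ by $n-j$.
\end{enumerate}

\subsection{The mirror matrix factorization}
Put $\tau=1$, so that all gradings become $\Z/2$-gradings. Write $V=V_0\oplus V_1$ for the resulting Floer algebra, with $V_0=HF_n$ and $V_1=HF_{n-1}$.

Following \cite[Section 3]{CHL}, choose hypertori $Y_1,\dots,Y_n\subset L$ dual to a basis of $H_1(L)$. Keep the connection $\rho$ on one edge of each Floer strip. On the other edge use a variable connection $z$, whose holonomy records the intersections with the $Y_i$. The weighted count of strips is a matrix $d(z)$ of Laurent polynomials with
\begin{equation}\label{eq:MF}
d(z)^2=\big(W(z)-W(\rho)\big)\cdot\mathrm{Id}.
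\end{equation}
This is the matrix factorization mirror to $(\phi_H(L),\rho)$. Its cohomology at $z=\rho$ is $V$. The levels of its generators record the energies, since a strip from $x$ to $y$ counted in $d(z)$ has energy $\fa(x)-\fa(y)+A/2$.

\begin{prop}[{\cite{Ch}, \cite{BC}, \cite[Propositions 4.2 and 4.3]{Sh}}]\label{prop:cl}
The algebra $V$ is the Clifford algebra of a nondegenerate quadratic form on $\C^n$, with its usual $\Z/2$-grading.
\end{prop}

We recall how this known result comes out of \eqref{eq:MF}. The factorization is homotopic to the pearl complex of $L$ \cite[Section 7]{CHL}. For a perfect Morse function the pearl complex is the exterior algebra on $\C^n$, and $d(z)$ is the Koszul differential of $\rho$ plus terms which lower the exterior degree. Since $\rho$ is critical, $d(\rho)=0$. Put $\theta_i=z_i\partial_{z_i}d\,|_{z=\rho}$. Differentiating \eqref{eq:MF} twice shows that $\theta_i\theta_j+\theta_j\theta_i$ is the logarithmic Hessian of $W$ at $\rho$. Up to sign, $\theta_i$ is multiplication by the class of $Y_i$. Its leading term is exterior multiplication, so the ordered products of these classes form a basis of $V$.

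We need two consequences. First, $V$ has a basis $\{\epsilon_I\}$, indexed by the subsets of $\{1,\dots,n\}$, such that
\begin{equation}\label{eq:basis}
\epsilon_I\epsilon_J=\pm\epsilon_{I\triangle J},
\end{equation}
where $\triangle$ is the symmetric difference. Second, every nonzero homogeneous element generates $V$ as a two-sided ideal.

\section{Slope of a Floer filtration}\label{sec:slope}

\subsection{Filtrations of a Clifford algebra}
By a \emph{filtration} of $V$ we mean a function $\nu:V\to\R\cup\{-\infty\}$ which equals $-\infty$ only at $0$ and whose sublevel sets are linear subspaces. A basis is \emph{adapted} to $\nu$ if each sublevel set is spanned by a part of it. The values of $\nu$ on an adapted basis, counted with multiplicity, do not depend on the basis. We call them the \emph{jumps} of $\nu$, and write $\mean(\nu)$ for their average.

\begin{lemma}\label{lem:ss}
Let $\nu_1,\nu_2,\nu_3$ be filtrations of $V$ such that $\nu_3(ab)\le\nu_1(a)+\nu_2(b)$ for all $a,b\in V$. Then
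$$\mean(\nu_3)\le\mean(\nu_1)+\mean(\nu_2).$$
\end{lemma}

\begin{proof}
Give $V$ the Hermitian product for which the $\epsilon_I$ are orthonormal, and put $m=2^n$. By Gram--Schmidt there are orthonormal bases $(a_i)$, $(b_j)$, $(c_k)$ adapted to $\nu_1,\nu_2,\nu_3$ respectively. Set
$$w_{ijk}=|\langle a_ib_j,c_k\rangle|^2.$$
The Hilbert--Schmidt norm of a bilinear or sesquilinear form can be computed in any orthonormal bases. Thus \eqref{eq:basis} gives
$$\sum_{j,k}w_{ijk}=\sum_J\|a_i\epsilon_J\|^2=m,\qquad \sum_{i,k}w_{ijk}=\sum_I\|\epsilon_Ib_j\|^2=m,$$
$$\sum_{i,j}w_{ijk}=\sum_{I,J}|\langle\epsilon_{I\triangle J},c_k\rangle|^2=m.$$
If $w_{ijk}\ne0$, then $c_k$ occurs in the expansion of $a_ib_j$, and so
$$\nu_3(c_k)\le\nu_3(a_ib_j)\le\nu_1(a_i)+\nu_2(b_j).$$
Multiply this inequality by $w_{ijk}/m^2$ and sum over $i,j,k$.
\end{proof}

\subsection{The slope}
For $\phi\in\cG$ define a filtration of $V$ by
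$$\nu_\phi(a_0+a_1)=\max\big\{\ell(a_0;\phi),\ \ell(a_1;\phi)+\tfrac A2\big\},\qquad a_0\in HF_n,\quad a_1\in HF_{n-1}.$$
By (S1), a class $a$ of any degree $j$ has $\nu_\phi(a)=\ell(a;\phi)+\frac A2(n-j)$. The number $n-j$ is additive under products, so (S3) gives
\begin{equation}\label{eq:mult}
\nu_{\phi\psi}(ab)\le\nu_\phi(a)+\nu_\psi(b).
\end{equation}

\begin{definition}
The slope of $\phi\in\cG$ is $s(\phi)=\mean(\nu_\phi)-\frac{nA}{4}$.
\end{definition}

\begin{prop}\label{prop:slope}
The slope has the following properties.
\begin{enumerate}
\item $s(\phi^{-1})=-s(\phi)$.
\item $|s(\phi\psi)-s(\phi)-s(\psi)|\le\frac{nA}{4}$.
\item There is a constant $C$ such that $|\nu_\phi(a)-s(\phi)|\le C$ for all $\phi$ and all $a\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The $k$-th jump of $\nu_\phi$ is the minimum, over $k$-dimensional subspaces of $V$, of the maximum of $\nu_\phi$ on the subspace. By (S2) it is continuous in the Hamiltonian. We may therefore assume that $\phi=\phi_H$ with $H$ nondegenerate.

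Each $CF_j(H)$ is finite dimensional. Choose bases adapted to the action filtration in which the differential maps some basis vectors injectively to basis vectors and the others to zero. The actions of the unpaired vectors of degree $j$ are the jumps of $\ell(\cdot\,;H)$ on $HF_j$. By (S6) the dual bases have the same property for $\overline H$. So a jump $r$ for $H$ in degree $j$ corresponds to a jump $-r$ for $\overline H$ in degree $n-j$. The associated jumps of $\nu_\phi$ and $\nu_{\phi^{-1}}$ add up to
$$\big(r+\tfrac A2(n-j)\big)+\big(-r+\tfrac A2j\big)=\tfrac{nA}2.$$
Letting $j$ run over two consecutive degrees, we get $\mean(\nu_\phi)+\mean(\nu_{\phi^{-1}})=nA/2$.

(2) Lemma \ref{lem:ss} and \eqref{eq:mult} give $s(\phi\psi)\le s(\phi)+s(\psi)+nA/4$. The opposite estimate follows by applying this to $\psi^{-1}\phi^{-1}$ and using (1).

(3) Let $B=\max_V\nu_{\mathrm{id}}$. Writing $a=1\cdot a$ in \eqref{eq:mult} gives $\nu_\phi(a)\le\nu_\phi(1)+B$. If $a\neq0$ is homogeneous, then $1=\sum b_iab_i'$ for some $b_i,b_i'\in V$, and hence $\nu_\phi(1)\le\nu_\phi(a)+2B$. The same bound for inhomogeneous $a$ follows from the definition of $\nu_\phi$. Thus all finite values of $\nu_\phi$ lie in an interval of length $3B$, which also contains their mean.
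\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Proposition \ref{prop:slope}, $s$ is a quasimorphism of defect at most $nA/4$. Define
$$\mu_\rho(\phi)=\lim_{N\to\infty}\frac{s(\phi^N)}N=\lim_{N\to\infty}\frac{\ell(1;\phi^N)}N.$$
Homogenization at most doubles the defect \cite[Corollary 2.59]{Ca}, so $D(\mu_\rho)\le nA/2$. By (S2), $\mu_\rho$ is the sum of its restriction to $\tHam(M)$ and the projection $\cG\to\R$. Its defect is therefore the same on the two groups.

If $e$ acts nontrivially on $V$, then $e\bullet1\ne0$. By (S5) and Proposition \ref{prop:slope}(3) we get $\mu_\rho\le\mu_e$. Both functions change sign under inversion, so they are equal.
\end{proof}

We record three properties for later use. The difference $\mu_\rho-\ell(1;\cdot)$ is bounded. The inequalities in (S2) hold for $\mu_\rho$. Finally, the quasi-state is defined on autonomous Hamiltonians by $\zeta(F)=\mu_\rho(\phi_F)$. It satisfies $\zeta(tF)=t\zeta(F)$, and (S4) together with conjugation invariance gives
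\begin{equation}\label{eq:control}
\zeta(F)=r\quad\text{if } F\equiv r \text{ on some Hamiltonian image of } L.
\end{equation}

\section{Examples}\label{sec:ex}

\subsection{$\bP^1$}
Let $L$ be a great circle in the sphere of area one. Then $A=1/2$ and $W=z+z^{-1}$, and we take $\rho=1$. Let $\phi$ be a rotation about a diameter of $L$, so that $L$ and $\phi(L)$ bound lunes of areas $a$ and $\frac12-a$. If energies are recorded by a variable $T$, the mirror factorization is, in a suitable gauge,
$$T^{a}(z-1)\cdot T^{\frac12-a}(1-z^{-1})=T^{\frac12}\big(W(z)-2\big).$$
For the mean-normalized Hamiltonian the two generators have levels $\frac a2$ and $\frac14-\frac a2$. The level of the unit varies with the angle of rotation, whereas the slope is always zero. The two levels agree exactly when the circles are perpendicular. We shall see that this configuration realizes the defect $1/4$.

\subsection{$\bP^n$}\label{subsec:Pn}
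Let lines have area one, so that $A=1/(n+1)$. The Clifford torus has
$$W=z_1+\dots+z_n+\frac1{z_1\cdots z_n}.$$
At $\rho=(1,\dots,1)$ the logarithmic Hessian is the matrix $(1+\delta_{ij})$, which has determinant $n+1$. The Calabi quasimorphism of \cite{EP1} is defined by the unit $e=[\C\bP^n]$, which acts on $V$ as the identity. Theorem \ref{thm:upper} therefore bounds its defect by $n/(2n+2)$.

\section{Balanced pairs}\label{sec:balanced}

We now generalize the pair of perpendicular great circles.

\begin{definition}
Let $L'=\psi(L)$, where $\psi$ is generated by a nondegenerate Hamiltonian. We call the pair $(L,L')$ \emph{balanced} if all chords of this Hamiltonian have the same level.
\end{definition}

For a balanced pair, every strip counted in the mirror factorization of $L'$ has energy $A/2$.

Fix Weinstein coordinates $(q,p)\in(\R/\Z)^n\times\R^n$ near $L$. Choose a smooth function $F\ge0$ on $M$ which vanishes exactly on $L$ and equals $|p|^2/2$ near $L$. Put $F'=F\circ\psi^{-1}$, and let $f_R,g_R\in\cG$ be generated by $RF$ and $RF'$.

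\begin{theorem}\label{thm:lower}
If $(L,L')$ is balanced, then $\mu_\rho(f_R)=\mu_\rho(g_R)=0$ for all $R$, and
$$\lim_{R\to\infty}\mu_\rho(f_Rg_R)=\frac{nA}2.$$
In particular $D(\mu_\rho)=nA/2$.
\end{theorem}

The idea is that the spectral invariant of $(f_Rg_R)^N$ is carried by a chord which runs alternately along $L'$ and $L$. The action of such a chord can be read off from the rotation of its linearized flow.

\subsection{Actions and angles}
Let $\cL\to M$ be the bundle of Lagrangian planes, and fix a compatible almost complex structure. Two transverse planes in a fibre can be written as $\Lambda=\bigoplus\R u_j$ and $\Lambda'=\bigoplus\R e^{i\gamma_j}u_j$, with $(u_j)$ a unitary basis and $0<\gamma_j<\pi$. Put
$$\angle(\Lambda,\Lambda')=\frac1\pi\sum_j\gamma_j.$$
This is a continuous function of the transverse pair, and $\angle(\Lambda',\Lambda)=n-\angle(\Lambda,\Lambda')$. We call $t\mapsto\bigoplus\R e^{it\gamma_j}u_j$, $0\le t\le1$, the \emph{short path} from $\Lambda$ to $\Lambda'$. The proof of the next lemma is given in Appendix \ref{app}.

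\begin{lemma}\label{lem:alpha}
There is a one-form $\alpha$ on $\cL$ with the following properties.
\begin{enumerate}
\item Let $u$ be a disc in $M$, and let $\Gamma$ be a loop in $\cL$ over $\partial u$. Then $\int_\Gamma\alpha=\Mas(u,\Gamma)-\frac2A\omega(u)$.
\item The integral of $\alpha$ over the short path from $\Lambda$ to $\Lambda'$ is $\angle(\Lambda,\Lambda')$.
\item If $\sigma,\lambda:[0,1]\to\cL$ cover the same path in $M$ and are transverse at all times, then
$$\int_\lambda\alpha-\int_\sigma\alpha=\angle(\sigma(1),\lambda(1))-\angle(\sigma(0),\lambda(0)).$$
\end{enumerate}
\end{lemma}

Every loop in $L$ bounds a disc in $M$. By (1) and monotonicity, the pullback of $\alpha$ under the Gauss map $x\mapsto T_xL$ integrates to zero over every loop. We write it as $d\vartheta$, and define $\vartheta':L'\to\R$ in the same way. For $x\in L\cap L'$ put
$$\angle(x)=\angle(T_xL,T_xL'),\qquad \kappa(x)=\vartheta'(x)-\vartheta(x)-\angle(x).$$

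\begin{lemma}\label{lem:kappa}
If $(L,L')$ is balanced, then $\kappa$ is constant.
\end{lemma}

\begin{proof}
Let $x,y\in L\cap L'$. Choose a disc $u$ whose boundary runs from $x$ to $y$ in $L$ and back in $L'$. Lift the two arcs by the Gauss maps. Close up the lifts by the short path from $T_yL$ to $T_yL'$ and by the reverse of the short path from $T_xL$ to $T_xL'$. The resulting loop $\Gamma$ satisfies $\int_\Gamma\alpha=\kappa(x)-\kappa(y)$, and $\Mas(u,\Gamma)$ is the Maslov index of the strip $u$.

Attaching $u$ turns a capping of the chord ending at $x$ into a capping of the chord ending at $y$. This changes the action and the degree by $\omega(u)$ and $\Mas(u,\Gamma)$, with a common sign. Since the two levels agree, $\omega(u)=\frac A2\Mas(u,\Gamma)$. Lemma \ref{lem:alpha}(1) gives $\kappa(x)=\kappa(y)$.
\end{proof}

\begin{lemma}\label{lem:action}
There is a constant $C_0$ with the following property. Let $\hat x$ be a capped chord of degree $n$ of any nondegenerate Hamiltonian $H$, and let $\lambda(t)=d\phi_H^t(T_{x(0)}L)$. Then
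$$|\cA(\hat x)|\ge\frac A2\Big|\int_\lambda\alpha\Big|-\Big|\int H_t(x(t))\,dt\Big|-C_0.$$
\end{lemma}

\begin{proof}
Close up $\lambda$ by the short path from $\lambda(1)$ to $T_{x(1)}L$, followed by the Gauss lift of the boundary arc of the capping. Call this loop $\Gamma$. By the definition of the grading, the Maslov index of $\Gamma$ agrees with $\pm|\hat x|$ up to an error bounded in terms of $n$. It is therefore bounded. The two added paths contribute at most $n+\max\vartheta-\min\vartheta$ to $|\int_\Gamma\alpha|$. By Lemma \ref{lem:alpha}(1), $|\omega(\hat x)|$ differs from $\frac A2|\int_\lambda\alpha|$ by a bounded amount.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
We have $\mu_\rho(f_R)=\mu_\rho(g_R)=0$ by \eqref{eq:control}. By (S2) and Theorem \ref{thm:upper}, the function $R\mapsto\mu_\rho(f_Rg_R)$ is nondecreasing on $[0,\infty)$ and takes values in $[0,nA/2]$. Call its limit $m_\infty$.

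Fix $N\ge1$. We shall show that
\begin{equation}\label{eq:goal}
N m_\infty\ge N\frac{nA}2-C.
\end{equation}
Here and below, $C$ denotes constants which are independent of $N$ and $R$. The theorem follows by dividing by $N$ and letting $N\to\infty$.

\medskip
\noindent\emph{Step 1: transversality.}
Choose finitely many functions whose differentials span every cotangent space of $M$. Let $h_\xi$ be the time-one map of their linear combination with coefficient vector $\xi$. For $\xi$ in a fixed small ball, the map $\xi\mapsto h_\xi(x)$ is a submersion for each $x\in M$. By the theorems of Sard and Fubini, we can choose $\xi$ in this ball such that $h_\xi(f_Rg_R)^N(L)$ is transverse to $L$ for almost every $R$.

Let $H_R$ be the concatenation of the $2N$ Hamiltonians $RF',RF,\dots,RF',RF$, in this order in time, followed by the Hamiltonian of $h_\xi$. Put $c(R)=\ell(1;H_R)$. Since $\ell(1;\cdot)-\mu_\rho$ is bounded, (S2) gives
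\begin{equation}\label{eq:cR}
|c(R)-N\mu_\rho(f_Rg_R)|\le C.
\end{equation}

\medskip
\noindent\emph{Step 2: a chord which stays close to the tori.}
The function $c$ is Lipschitz and nondecreasing by (S2), and it is bounded by \eqref{eq:cR}. Thus $\int_1^\infty c'(R)\,dR<\infty$. Since $1/R$ is not integrable, there is a sequence $R_k\to\infty$ such that $H_{R_k}$ is nondegenerate, $c$ is differentiable at $R_k$, and $R_kc'(R_k)\to0$.

For $R$ near $R_k$, the capped chords of degree $n$ form finitely many smooth families. By (S1), the action of one of these families equals $c(R)$ along a sequence of values $R\ne R_k$ tending to $R_k$. At $R_k$ this family has action $c(R_k)$, and the derivative of its action is $c'(R_k)$. Denote its member at $R_k$ by $\hat x^k$.

Let $x^k_0,\dots,x^k_{2N}$ be the endpoints of the first $2N$ segments of this chord. The derivative of the action along a family of chords is the integral of $\partial_RH_R$ over the chord. Each of $F$ and $F'$ is preserved by its own flow. Hence
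\begin{equation}\label{eq:small}
\sum_{\substack{0\le i<2N\\ i\text{ even}}}R_kF'(x^k_i)+\sum_{\substack{0\le i<2N\\ i\text{ odd}}}R_kF(x^k_i)=R_kc'(R_k)\longrightarrow0.
\end{equation}
Each term is nonnegative, so each term tends to zero. Also $x_0^k\in L$. It follows that both $F(x_i^k)$ and $F'(x_i^k)$ tend to zero for $i<2N$. After passing to a subsequence we have $x^k_i\to x_i$, with $x_0,\dots,x_{2N-1}\in L\cap L'$ and $x_{2N}\in L$.

\medskip
\noindent\emph{Step 3: one segment.}
Let $\lambda^k$ be the path of planes associated with $\hat x^k$ in Lemma \ref{lem:action}, and let $\lambda_i^k$ be its value at $x^k_i$. We show by induction that $\lambda_i^k$ tends to $T_{x_i}L$ for even $i$, and to $T_{x_i}L'$ for odd $i$. This is clear for $i=0$. At the same time we compute the integral of $\alpha$ over each segment.

Suppose that $i$ is odd, and write $R=R_k$. For large $k$ the segment starting at $x_i^k$ lies in the Weinstein chart of $L$. It is an orbit of the flow
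$$(q,p)\mapsto(q+\varepsilon Rtp,\ p),\qquad 0\le t\le1,$$
where $\varepsilon=\pm1$ is fixed by the sign convention for Hamiltonian vector fields. This flow preserves the Lagrangian distribution $\sigma=\{\delta p=0\}$, which equals $TL$ along $L$.

By induction $\lambda^k_i$ is close to $T_{x_i}L'$, which is transverse to $\sigma$. So $\lambda_i^k=\{\delta q=S_k\,\delta p\}$ for a bounded sequence of symmetric matrices $S_k$. The path $\lambda^k$ stays transverse to $\sigma$ along the segment, and it ends at
$$\lambda^k_{i+1}=\{\delta p=(S_k+\varepsilon R\cdot\mathrm{Id})^{-1}\delta q\}.$$
This plane tends to $T_{x_{i+1}}L$, as claimed. It is the graph over $\sigma$ of a definite form, whose inverse is $\varepsilon R\cdot\mathrm{Id}$ plus a bounded term. Replacing the complement $\{\delta q=0\}$ by the orthogonal complement of $\sigma$ changes only the bounded term. The numbers $\tan\gamma_j$ are the eigenvalues of the resulting form, so they are small and have a common sign. Therefore
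$$\angle(\sigma,\lambda^k_{i+1})\longrightarrow a_\infty,$$
where $a_\infty\in\{0,n\}$ depends only on the sign conventions.

Regard $\sigma$ as a section of $\cL$, and extend $\vartheta$ to the chart as a function of $q$. The one-form $\sigma^*\alpha-d\vartheta$ vanishes on $TL$, so its value on each $\partial/\partial q_j$ is $O(|p|)$. Its integral over the segment is thus $O(R|p|^2)$, which tends to zero by \eqref{eq:small}. By Lemma \ref{lem:alpha}(3), the integral of $\alpha$ over this segment of $\lambda^k$ tends to
\begin{equation}\label{eq:odd}
\vartheta(x_{i+1})-\vartheta(x_i)+a_\infty-\angle(x_i).
\end{equation}

For even $i$ the same argument applies in the chart transported by $\psi$. The constant $a_\infty$ is the same, because $\psi$ is symplectic. The limit is now
\begin{equation}\label{eq:even}
\vartheta'(x_{i+1})-\vartheta'(x_i)+a_\infty-\big(n-\angle(x_i)\big).
\end{equation}

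\medskip
\noindent\emph{Step 4: summation.}
The sum of \eqref{eq:odd} and \eqref{eq:even} over $0\le i<2N$ is
$$N(2a_\infty-n)-\sum_{i=0}^{2N-1}(-1)^i\kappa(x_i)+\vartheta(x_{2N})-\vartheta(x_0).$$
The alternating sum vanishes by Lemma \ref{lem:kappa}, and $|2a_\infty-n|=n$. The last segment of the chord follows the isotopy of $h_\xi$. Since $\cL$ is compact, this segment contributes a bounded amount to $\int\alpha$. Hence for large $k$,
$$\Big|\int_{\lambda^k}\alpha\Big|\ge nN-C.$$
By \eqref{eq:small}, the integral of $H_{R_k}$ over the chord has absolute value at most $C$ for large $k$. Lemma \ref{lem:action} now gives $|c(R_k)|\ge NnA/2-C$. Together with \eqref{eq:cR}, this proves \eqref{eq:goal}. \qed

\section{Toric Fano manifolds}\label{sec:toric}

Let $M$ be a monotone toric manifold with moment polytope $A\cdot P$, where
$$P=\{p\in\R^n:\langle p,w_i\rangle\ge-1\text{ for all }i\}$$
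and the $w_i$ are the primitive inward normals. The open orbit is $(\R/\Z)^n\times\mathrm{int}(AP)$, an open subset of the cotangent bundle of the torus, with coordinates $(q,p)$. The central fibre $L=\{p=0\}$ is monotone, and its discs of Maslov index two have area $A$.

\subsection{Idempotents and critical points}\label{subsec:idem}
The potential of $L$ is $W=\sum_iz^{w_i}$. With the Novikov variable set to $1$, the quantum homology of $M$ is isomorphic to the Jacobian ring of $W$. Under this isomorphism a class acts on the unit of the Floer homology of $(L,\rho)$ through its value at $\rho$; see \cite{FOOO} and \cite[Section 1.1]{Sm}.

A field factor is reduced, and it stays reduced under extension of scalars in characteristic zero. Its unit $e$ is therefore supported at nondegenerate critical points of $W$. If $\rho$ is any of them, then Assumption \ref{assum} holds, and $\mu_e=\mu_\rho$ by Theorem \ref{thm:upper}. There is always at least one field factor, because $W$ has a nondegenerate critical point with positive coordinates \cite{Ga}.

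\subsection{Construction of a balanced pair}
We would like to take a product of $n$ copies of a balanced pair of curves, but such a product need not fit in the polytope. We therefore make one move at a time, each supported near a single line segment.

\begin{prop}\label{prop:balanced}
If $P$ satisfies \eqref{eq:star}, then the central fibre belongs to a balanced pair.
\end{prop}

\begin{proof}
Choose $b>A/2$ such that the segments $[-b,b]\,v_j$ lie in $\mathrm{int}(AP)$. Consider the annulus $\R/\Z\times(-b,b)$ with coordinates $(\Theta,y)$. Each side of its core circle has area $b$. So there is an embedded essential circle which meets the core transversely in two points and cuts off a disc of area $A/2$ on each side. This circle is exact. It is therefore the image of the core under the time-one map of a compactly supported Hamiltonian $h_t(\Theta,y)$.

The Hamiltonian $h$ has two chords. They are joined by a bigon of index one and area $A/2$. With cappings in the annulus, the quantity $\cA(\hat x)-\frac A2|\hat x|$ thus has the same value on both chords.

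Write $p=\sum_jy_jv_j$ and $\Theta_j=\langle v_j,q\rangle\in\R/\Z$. Then $p\,dq=\sum_jy_j\,d\Theta_j$. The functions $(\Theta_j,y_j)$ define a finite covering of $(T^*S^1)^n$ by the cotangent bundle of the torus. This covering preserves the Liouville form, the zero section and the vertical distribution. Put
$$H^j_t=h_t(\Theta_j,y_j)\prod_{i\ne j}\chi(y_i),$$
where $\chi$ is a cutoff function equal to $1$ near $0$. If the support of $\chi$ is small, then $H^j$ is compactly supported in the open orbit, and it extends by zero to $M$. Let $\psi$ be generated by the concatenation of $H^1,\dots,H^n$.

The flow of $H^j$ preserves $y_i$ for $i\ne j$. Hence along a trajectory of the concatenation, $y_i$ changes only during the $i$-th stage. A chord starts and ends on $\{y=0\}$, so along a chord $y_i$ vanishes outside the $i$-th stage. It follows that all the cutoff factors equal $1$ near every chord.

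The chords of $\psi$ are therefore exactly the lifts of $n$-tuples of chords of $h$, traversed one after another. Their linearized flows are those of the product. In particular they are nondegenerate. With cappings in the open orbit, the action and the degree are computed from the Liouville form and the vertical distribution along the chord. Each of them is thus a sum over the $n$ factors. Consequently all chords of $\psi$ have the same level.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Section \ref{subsec:idem}, each Entov--Polterovich quasimorphism of $M$ is of the form $\mu_\rho$. Proposition \ref{prop:balanced} and Theorem \ref{thm:lower} give $D(\mu_\rho)=nA/2$.

For $\C\bP^n$ we have $P=\{p_i\ge-1,\ \sum p_i\le1\}$ and $A=1/(n+1)$. The standard basis of $\Z^n$ satisfies \eqref{eq:star}. The Calabi quasimorphism was identified with $\mu_\rho$ in Section \ref{subsec:Pn}.
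\end{proof}

\section{Applications}\label{sec:app}

\subsection{The Poisson bracket inequality}
The argument of \cite{EPZ} gives the inequality of Theorem \ref{thm:pb} with the constant $2D(\mu_\rho)$. We gain the factor two needed for sharpness by splitting the flow symmetrically, as in Strang's scheme.

\begin{proof}[Proof of Theorem \ref{thm:pb}]
Let $f^t,g^t\in\cG$ be the flows of $F$ and $G$. Put $B=\|\{F,G\}\|_{C^0}$ and $D=D(\mu_\rho)$. The path $f^tg^t$ is generated by $F+G\circ f^{-t}$, which differs from $F+G$ by at most $tB$. The same estimate holds for $g^tf^t$. Concatenate these two paths, each run for time $r$. By (S2),
$$|\mu_\rho(f^rg^{2r}f^r)-2r\,\zeta(F+G)|\le r^2B.$$
The element $f^rg^{2r}f^r$ is conjugate to $f^{2r}g^{2r}$, so
$$|\mu_\rho(f^rg^{2r}f^r)-2r\,\zeta(F)-2r\,\zeta(G)|\le D.$$
Therefore
$$|\zeta(F+G)-\zeta(F)-\zeta(G)|\le\inf_{r>0}\Big(\frac D{2r}+\frac{rB}2\Big)=\sqrt{DB}.$$
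The inequality now follows from Theorem \ref{thm:upper}.

For sharpness we use three perpendicular great circles, a configuration considered in \cite{BEP}. On the sphere of area one take cylindrical coordinates $\varphi\in\R/2\pi\Z$ and $z\in[-1,1]$, so that the area form is $d\varphi\wedge dz/4\pi$. Fix $\delta>0$. Choose a smooth function $v(\varphi)$ with
$$v(0)=v(\pi)=0,\qquad v(\pm\pi/2)=1,\qquad |v'|\le\tfrac2\pi(1+\delta).$$
Choose a smooth function $w(z)$ which vanishes near $\pm1$ and satisfies $w(0)=1$ and $|(w^2)'|\le1+\delta$. Put $F_0=wv$ and $G_0=w(1-v)$.

Each of $F_0$, $G_0$ and $F_0+G_0-1$ vanishes on a great circle. Moreover
$$dF_0\wedge dG_0=\tfrac12v'\,(w^2)'\,d\varphi\wedge dz,$$
so $|\{F_0,G_0\}|\le4(1+\delta)^2$.

On $(S^2)^n$ we have $A=1/2$. Let $F=\sum_iF_0(x_i)$ and $G=\sum_iG_0(x_i)$. By \eqref{eq:control} we have $\zeta(F)=\zeta(G)=0$ and $\zeta(F+G)=n$, while $\|\{F,G\}\|_{C^0}\le4n(1+\delta)^2$. Letting $\delta\to0$ shows that no constant smaller than $n/4=nA/2$ is possible.
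\end{proof}

This example also gives a proof of $D(\mu_\rho)\ge nA/2$ on $(S^2)^n$ which is independent of Section \ref{sec:balanced}. We do not know whether the constant in Theorem \ref{thm:pb} is optimal for $\C\bP^n$ with $n\ge2$.

\subsection{An inequality of Milnor--Wood type}
A product of $g$ commutators is the boundary holonomy of a flat bundle over a surface of genus $g$ with one boundary component. Theorem \ref{thm:main} determines how large the quasimorphism of such a holonomy can be.

\begin{corollary}\label{cor:MW}
Let $M$ be as in Theorem \ref{thm:main}, and let $\mu$ be an Entov--Polterovich quasimorphism of $M$. For every $g\ge1$,
$$\sup\,\mu\big([\phi_1,\psi_1]\cdots[\phi_g,\psi_g]\big)=(2g-1)\frac{nA}2,$$
where the supremum is taken over all $\phi_i,\psi_i\in\tHam(M)$. The class defined by $\mu$ in the second bounded cohomology of $\tHam(M)$ has norm $nA/4$.
\end{corollary}

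\begin{proof}
Put $D=nA/2$. By Bavard's lemma \cite{Ba}, the supremum of $\mu$ on commutators equals its defect $D$. A product of $g$ commutators therefore has $\mu\le gD+(g-1)D$. Conversely, the $(2g-1)$-st power of a commutator is a product of $g$ commutators \cite{Cu}. By homogeneity the bound is sharp.

The bounded class of $\mu$ is represented by the coboundary of the slope, which has norm at most $nA/4$. Any representative is the coboundary of a quasimorphism with homogenization $\mu$, and so has norm at least $D/2$ by \cite[Corollary 2.59]{Ca}.
\end{proof}

\appendix
\section{The Maslov form}\label{app}

We prove Lemma \ref{lem:alpha}. The construction is standard; compare \cite{CG} for the K\"ahler--Einstein case.

Let $S\to M$ be the unit circle bundle of $(\Lambda^n_\C TM)^{\otimes2}$. Its first Chern class is $2c_1(M)=\frac2A[\omega]$. We can therefore choose a connection form $\alpha_0$ on $S$ which has integral $1$ over each fibre, and such that $d\alpha_0$ is the pullback of $-\frac2A\omega$. Define ${\det}^2:\cL\to S$ by sending a plane with orthonormal basis $(u_j)$ to $(u_1\wedge\dots\wedge u_n)^{\otimes2}$. Put $\alpha=({\det}^2)^*\alpha_0$.

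To prove (1), choose a unitary trivialization of $u^*TM$. It gives a section $\eta$ of $S$ over the disc. The Maslov index $\Mas(u,\Gamma)$ is the winding number of ${\det}^2\Gamma$ relative to $\eta$. By Stokes' theorem,
$$\int_\Gamma\alpha=\Mas(u,\Gamma)+\int_{\partial u}\eta^*\alpha_0=\Mas(u,\Gamma)-\frac2A\,\omega(u).$$

For transverse planes we have
$${\det}^2\Lambda'=e^{2\pi i\angle(\Lambda,\Lambda')}\,{\det}^2\Lambda.$$
Along the short path the exponent grows linearly from zero, which gives (2). Finally, multiplying a path in $S$ by $e^{2\pi i\,r(t)}$ changes the integral of $\alpha_0$ by $r(1)-r(0)$. Taking $r(t)=\angle(\sigma(t),\lambda(t))$ gives (3). \qed

\end{document}
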